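\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=3cm,right=3cm,top=1in,bottom=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
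\newcommand{\cV}{\mathcal{V}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\Mean}{\mathbf{M}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\textbf{\large THE CONJUGATE FILTRATION OF AN ABELIAN VARIETY\\ IN CHARACTERISTIC ZERO}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
Let $A$ be an abelian variety in characteristic zero. We show that the classes in $H^n_{\dR}(A)$ which lie in the $i$-th step of the conjugate filtration modulo almost all primes form a space of dimension at most $h^{i,n-i}+\dots+h^{n-i,i}$. In particular they vanish for $2i>n$, which settles, for abelian varieties and in this range, the problem of comparing the conjugate and coniveau filtrations. The main step is a sharp inequality: on average over the places of a number field, a nonzero class of degree $n$ has conjugate level at most $n/2$.
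\end{abstract}

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

The de Rham cohomology of a smooth projective variety in characteristic $p$ carries, besides the Hodge filtration, a second filtration which comes from the Cartier isomorphism. Katz \cite{Katz72} called it the conjugate filtration, because it has the shape of the complex conjugate of the Hodge filtration. For a variety $X$ in characteristic zero one obtains such a filtration at almost every prime. The idea of using all of them at once to detect algebraic cycles goes back to Ogus \cite{Ogus}, and leads to the following object.

\begin{definition}[Conjugate filtration; see Definition~\ref{def:con}]
Let $X$ be a smooth projective variety over a field of characteristic zero. We write $F^i_{\con}H^n_{\dR}(X)$ for the space of classes whose reductions, at all closed points of a suitable finitely generated ring of definition, lie in the $i$-th step of the conjugate filtration.
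\end{definition}

A class supported in codimension $i$ has this property. The coniveau filtration $N^\bullet$ therefore satisfies $N^i\subseteq F^i_{\con}$, and the problem is to decide whether
\begin{equation}\label{eq:problem}
N^iH^n_{\dR}(X)=F^i_{\con}H^n_{\dR}(X).\tag{$*$}
\end{equation}
This is an analogue of the generalised Hodge and Tate conjectures which uses only congruences modulo $p$. Hodge theory bounds the dimension of the left side by $\sum_{a=i}^{n-i}h^{a,n-a}(X)$. In particular, for $2i>n$ the problem is to show that the right side is zero.

Even this vanishing is not formal. Modulo any single large prime, the $i$-th step has dimension $\sum_{a\ge i}h^{a,n-a}(X)$. The Weil conjectures do not apply directly either, since $F^i_{\con}$ is not known to be stable under crystalline Frobenius. For $n=i=1$, the vanishing says that a differential of the second kind which is locally exact modulo almost all primes is exact. This was obtained by transcendence methods, through the work of the Chudnovskys \cite{CC} and Andr\'e \cite{Andre89,Andre04}, and it also follows from Bost's theorem on algebraic leaves \cite[Theorem~2.3]{Bost}. Building on Gasbarri \cite{Gasbarri} and Herblot \cite{Herblot}, Tang \cite{Tang} proved versions of Bost's theorem which assume the congruences only on a set of primes of large density. On an abelian variety the case $i=n$ reduces formally to $n=i=1$. As far as we know, the vanishing for general abelian varieties was open from $(n,i)=(3,2)$ on.

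Call $X$ an \emph{image of a product of curves} if, over an algebraic closure, it receives a surjective morphism from a product of smooth projective connected curves. Every abelian variety is of this kind.

\begin{theoremintro}[See Theorem~\ref{thm:dimension}]\label{thmA}
Let $X$ be an abelian variety over a field of characteristic zero, or more generally a smooth projective image of a product of curves. For all integers $n,i\ge0$,
\[
\dim F^i_{\con}H^n_{\dR}(X)\le\sum_{a=i}^{n-i}h^{a,n-a}(X).
\]
In particular, if $2i>n$, then $F^i_{\con}H^n_{\dR}(X)=0$ and \eqref{eq:problem} holds.
\end{theoremintro}

We deduce Theorem~\ref{thmA} from a statement about arbitrary subspaces. Suppose that $X$ is defined over a number field $K$, and let $V$ be a subspace of $H^n_{\dR}(X)$. For almost every finite place $v$, the reduction $V_v$ has a \emph{conjugate degree} $\deg V_v:=\sum_{a\ge1}\dim(V_v\cap F^a_{\con})$.

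\begin{theoremintro}[Semistability on average; see Theorem~\ref{thm:semistable}]\label{thmB}
Let $X$ be a smooth projective image of a product of curves over a number field $K$. For every subspace $V\subseteq H^n_{\dR}(X)$,
\[
\limsup_{x\to\infty}\ \frac1{\log x}\sum_{p\le x}\frac{\log p}{p}\sum_{v\mid p}\frac{[K_v:\Q_p]}{[K:\Q]}\deg V_v\ \le\ \frac n2\dim V.
\]
\end{theoremintro}

Both theorems are sharp (Examples~\ref{ex:sharp}), and neither assumes the existence of primes of ordinary reduction. Theorem~\ref{thmB} also makes the vanishing quantitative: for $2i>n$, a nonzero class of degree $n$ lies in the $i$-th step at a proportion at most $n/2i$ of the places (Corollary~\ref{cor:density}).

The heart of the proof is the case $n=1$ of Theorem~\ref{thmB}. We integrate the classes in $V$ near the origin of an abelian variety, and estimate an interpolation determinant, in the sense of Laurent \cite{Laurent}, built from the resulting abelian integrals. The determinant is small at the archimedean places because theta functions have order two. Playing this against $p$-adic denominators is the idea of \cite{CC,Andre04,Bost}. The additional point here is that the determinant involves \emph{all} jets up to a given order. At each place we may therefore compute it in coordinates adapted to the Cartier operator, and the bound for its denominator is proportional to the rank of that operator on $V_v$. Determinants which record a drop in rank at many primes were also used recently, for different questions, by Matsusaka \cite{Matsusaka} and Bachmann \cite{Bachmann}. To pass from $H^1$ to its tensor powers, we use the instability flag as in Ramanan--Ramanathan \cite{RR} and in Totaro's proof \cite{Totaro} of the tensor product theorem of Faltings--W\"ustholz \cite{FW94}.

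We do not prove \eqref{eq:problem} in general for $2i\le n$. In that range Theorem~\ref{thmA} gives only the numerical bound that \eqref{eq:problem} predicts, although for powers of an elliptic curve over $\Q$ we do obtain the case $n=2i$ (Corollary~\ref{cor:elliptic}). It is also natural to ask whether Theorem~\ref{thmB} holds for every smooth projective variety. Our argument depends on the group law and does not address this.

\subsection*{Notation.}

We write $h^{a,b}(X):=\dim H^b(X,\Omega^a_X)$. For a finite place $v\mid p$ of a number field $K$, we denote by $\cO_v$ the ring of integers of $K_v$ and by $k_v$ its residue field. We normalise $|\cdot|_v$ by $|p|_v=p^{-1}$, and put $n_v:=[K_v:\Q_p]/[K:\Q]$. ``Almost all'' means all but finitely many. A subscript $v$ on a variety, vector space or vector over $K$ denotes its reduction with respect to an integral model; two models give the same reduction for almost all $v$. For $\beta\in\N^g$ we put $|\beta|:=\beta_1+\dots+\beta_g$.

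\section{The conjugate filtration}

This section fixes the definitions and collects the standard facts used later.

\subsection{Review in positive characteristic}\label{subsec:review}

Let $Y$ be a smooth projective variety over a perfect field $k$ of characteristic $p$, and let $\cH^b$ be the cohomology sheaves of $\Omega^\bullet_Y$. The \emph{conjugate filtration} is
\[
F^a_{\con}H^n_{\dR}(Y):=\operatorname{im}\big(\mathbb{H}^n(Y,\tau_{\le n-a}\Omega^\bullet_Y)\longrightarrow H^n_{\dR}(Y)\big).
\]
It is the abutment filtration of the spectral sequence $H^a(Y,\cH^b)\Rightarrow H^{a+b}_{\dR}(Y)$. We need the following properties, for which see \cite[Section~7]{Katz70} and \cite[Section~2]{Katz72}.
\begin{enumerate}
\item The filtration is compatible with pullbacks, cup products and extensions of perfect fields.
\item The first step $F^1_{\con}H^n_{\dR}(Y)$ is the kernel of $H^n_{\dR}(Y)\to H^0(Y,\cH^n)$. For $n=2$, it therefore contains the first Chern class of every line bundle.
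\item The Cartier operator is a $p^{-1}$-linear isomorphism $\Car:\cH^b\to\Omega^b_Y$. On a closed $1$-form written in formal local coordinates, it is given by
\[
\Car\Big(\sum_{j,\beta}a_{j,\beta}\,x^\beta\frac{dx_j}{x_j}\Big)=\sum_{j,\gamma}a_{j,p\gamma}^{1/p}\,x^\gamma\frac{dx_j}{x_j}.
\]
\item If the Hodge to de Rham spectral sequence of $Y$ degenerates, then so does the conjugate one, and $\dim\gr^a_{\con}H^n_{\dR}(Y)=h^{n-a,a}(Y)$.
\end{enumerate}
The hypothesis in (4) holds for curves, abelian varieties and their products. It also holds for almost all reductions of a smooth projective variety over a number field.

\begin{lemma}\label{lem:kunneth}
For an abelian variety $Y$ over $k$, the conjugate filtration on $H^n_{\dR}(Y)=\bigwedge^nH^1_{\dR}(Y)$ is the exterior power of the one on $H^1_{\dR}(Y)$. For a product of curves and abelian varieties, it is the tensor product of the conjugate filtrations of the factors.
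\end{lemma}

\begin{proof}
By (1), the exterior or tensor product filtration is contained in the conjugate filtration. By (4), corresponding steps have the same dimension.
\end{proof}

\begin{notation}[Level and degree]
Let $T$ be a vector space with a finite decreasing filtration $T=F^0\supseteq F^1\supseteq\cdots$. The \emph{level} $\lev\xi$ of a nonzero $\xi\in T$ is the largest $a$ with $\xi\in F^a$. The \emph{degree} of a subspace $V\subseteq T$ is $\deg V:=\sum_{a\ge1}\dim(V\cap F^a)$. It is the sum of the levels of a basis of $V$ adapted to the filtration. An injective filtered map does not decrease levels or degrees.
\end{notation}

\subsection{The conjugate filtration in characteristic zero}

\begin{definition}[Conjugate filtration]\label{def:con}
Let $X$ be a smooth projective variety over a field $k$ of characteristic zero. A class $\xi\in H^n_{\dR}(X)$ belongs to $F^i_{\con}H^n_{\dR}(X)$ if there are a finitely generated subring $R\subseteq k$, a smooth projective model $\mathcal X$ of $X$ over $R$, and a lift of $\xi$ to $H^n_{\dR}(\mathcal X/R)$ whose restriction to $\mathcal X_y$ lies in $F^i_{\con}H^n_{\dR}(\mathcal X_y)$ for every closed point $y$ of $\Spec R$.
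\end{definition}

The condition is preserved when $R$ is enlarged, so it defines a $k$-linear subspace. Over a number field, it says that $\xi_v\in F^i_{\con}H^n_{\dR}(X_v)$ for almost all $v$.

\begin{remark}
Let $Y$ be as in Section~\ref{subsec:review}, and let $Z\subseteq Y$ be closed of codimension at least $i$. The sheaves $\Omega^b_Y$ are locally free, so $H^a_Z(Y,\cH^b)=0$ for $a<i$. Hence $\mathbb H^n_Z(Y,\tau_{>n-i}\Omega^\bullet_Y)=0$, and every class supported on $Z$ lies in $F^i_{\con}$. Spreading out gives the inclusion $N^i\subseteq F^i_{\con}$ stated in the introduction.
\end{remark}

\begin{definition}[Upper mean]
Let $K$ be a number field, and let $\phi$ be a bounded real function defined at almost all finite places of $K$. Its \emph{upper mean} is
\[
\Mean(\phi):=\limsup_{x\to\infty}\frac1{\log x}\sum_{p\le x}\frac{\log p}p\sum_{v\mid p}n_v\,\phi(v).
\]
The upper mean of a set of places is that of its indicator function.
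\end{definition}

The upper mean is monotone, subadditive and positively homogeneous. It does not change when $\phi$ is pulled back to a finite extension of $K$. Mertens' estimate $\sum_{p\le x}(\log p)/p=\log x+O(1)$ gives $\Mean(\phi+c)=\Mean(\phi)+c$ for every constant $c$.

\section{Semistability in degree one}\label{sec:one}

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. Put $H:=H^1_{\dR}(A)$, and let $C_v:=F^1_{\con}H^1_{\dR}(A_v)$, a subspace of $H_v$ of dimension $g$. The aim of this section is to show that a subspace $S\subseteq H$ meets $C_v$ on average in at most half of its dimension (Theorem~\ref{thm:one}).

In Sections~\ref{subsec:leaf} to~\ref{subsec:det} we assume that $A$ is absolutely simple, of dimension $g\ge1$, and that $s:=\dim S$ satisfies $s\ge g$. We put $\kappa:=1+s/g$. All constants, including implied ones, may depend on $A$, $S$ and the choices made in Section~\ref{subsec:leaf}, but not on the degree $D$ introduced there.

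\subsection{The graph of the abelian integrals}\label{subsec:leaf}

Let $A^\natural$ be the universal vector extension of $A$, and let $B$ be the kernel of $A^\natural\to A$. Recall that $\Hom(A^\natural,\mathbb G_a)=0$, and that the invariant $1$-forms on $A^\natural$ map isomorphically onto $H^1_{\dR}(A^\natural)\cong H$ \cite{MM,Coleman}. We thus identify $\Lie A^\natural$ with $H^\vee$, and the vector group $B$ with a subspace of $H^\vee$.

\begin{construction}[The group attached to $S$]\label{con:group}
Regard $S^\vee$ as a vector group, and put
\[
G:=(A^\natural\times S^\vee)\big/\{(y,y|_S)\mid y\in B\}.
\]
This is a connected commutative algebraic group of dimension $g+s$, and an extension of $A$ by $S^\vee$. Let $W\subseteq\Lie G$ be the image of $\{(y,y|_S)\mid y\in H^\vee\}$. It projects isomorphically onto $\Lie A$.

Choose a basis $\eta_1,\dots,\eta_s$ of $S$, and let $t_1,\dots,t_s$ be the corresponding linear coordinates on $S^\vee$. The invariant forms $dt_i-\eta_i$ descend to $G$, and $W$ is their common kernel.

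Choose an affine neighbourhood $U$ of $0$ in $A$, with \'etale coordinates $x_1,\dots,x_g$ vanishing at $0$, and a section $\tau:U\to A^\natural$ with $\tau(0)=0$. The closed form $\omega_i:=\tau^*\eta_i$ represents the restriction to $U$ of the class $\eta_i$. The section $\tau$ identifies the inverse image of $U$ in $G$ with $U\times\mathbb A^s$, and the forms above become $dt_i-\omega_i$. So the formal subgroup $\exp W$ is the graph
\[
t_i=u_i(x),\qquad u_i\in K[\![x]\!],\quad du_i=\omega_i,\quad u_i(0)=0.
\]
Let $\fm$ be the maximal ideal of $K[\![x]\!]$, and let $z_1,\dots,z_g$ be the linear coordinates on $W\cong\Lie A$ given by the $dx_j(0)$. The exponential map identifies $K[\![x]\!]$ with $K[\![z]\!]$, and $x_j\equiv z_j$ modulo $\fm^2$.
\end{construction}

\begin{construction}[Auxiliary functions]\label{con:functions}
By Serre \cite{Serre79} (see also \cite{FW84}), there is a locally closed embedding $G\subseteq\mathbb P^L_K$ with the following property. For every embedding $\sigma:K\to\C$, the exponential map of $G_\sigma$ is given by entire functions $\Theta_0,\dots,\Theta_L$ without common zeros, such that
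\[
|\Theta_j(z)|\le\exp\big(c_0(1+\|z\|^2)\big).
\]
We only use their restrictions to $W\otimes_\sigma\C$, with the norm $\|z\|:=\max_j|z_j|$.

We have $\Pic(U\times\mathbb A^s)=\Pic(U)$. After shrinking $U$, the embedding is therefore given on $U\times\mathbb A^s$ by polynomials $F_0,\dots,F_L\in\cO(U)[t_1,\dots,t_s]$ without common zeros. We may assume that $F_0(0,0)=1$. Put
\[
f_j:=F_j(x,u(x))\in K[\![x]\!],\qquad f_P:=P(f_0,\dots,f_L)
\]
for every homogeneous polynomial $P$ over $K$. Let $\cV_D\subseteq K[\![x]\!]$ be the space of the $f_P$ with $P$ homogeneous of degree $D$. After multiplying all the $\Theta_j$ by one constant, we have $\Theta_j=\theta\cdot\sigma(f_j)$ in $\C[\![z]\!]$, for a power series $\theta$ with $\theta(0)=1$.
\end{construction}

\subsection{Interpolation of jets}\label{subsec:interpolation}

Here we show that $\cV_D$ contains all jets up to the order allowed by its dimension, apart from a constant factor. The input is the following special case of Philippon's zero estimate.

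\begin{theorem}[{\cite[Th\'eor\`eme~2.1]{Philippon}}]\label{thm:philippon}
Let $G\subseteq\mathbb P^L_{\C}$ be a connected commutative algebraic group of dimension $d$, and let $W\subseteq\Lie G$ be a subspace. There is a constant $c$ with the following property. Suppose that a homogeneous polynomial of degree $D\ge1$ does not vanish identically on $G$, and vanishes at $0$ along $\exp W$ to order at least $dT+1$, where $T\ge1$ is an integer. Then there is a connected algebraic subgroup $G'\ne G$ such that
\[
T^{\dim W/(W\cap\Lie G')}\le c\,D^{\dim G/G'}.
\]
\end{theorem}

\begin{lemma}\label{lem:zero}
There is a constant $c_1$ such that $\ord f_P\le c_1D^\kappa$ for every homogeneous $P$ of degree $D\ge1$ which does not vanish identically on $G$.
\end{lemma}

\begin{proof}
Extend scalars to $\C$. Suppose that $\ord f_P\ge(g+s)T+1$, and let $G'$ be given by Theorem~\ref{thm:philippon}. Since $A$ is absolutely simple, the image of $G'$ in $A$ is $0$ or $A$.

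In the first case $W\cap\Lie G'=0$, so $T^g\le cD^{g+s}$.

In the second case $G/G'$ is a nonzero quotient of the vector group $S^\vee$. The homomorphism $A^\natural\to G/G'$ is then zero. Consequently, the element of $W$ defined by $y\in H^\vee$ has the same image in $\Lie(G/G')$ as $y|_S$. It follows that $W\to\Lie(G/G')$ is surjective. The two exponents in Theorem~\ref{thm:philippon} are thus equal and positive, and $T=O(D)$.

In both cases $T=O(D^\kappa)$.
\end{proof}

That zero estimates lead to interpolation estimates is due to Masser \cite{Masser}; see Fischler \cite{Fischler} for a version with multiplicities. For a single point there is a short direct argument.

\begin{proposition}[Interpolation]\label{prop:interpolation}
There is a constant $0<\varepsilon\le1$ such that, for every large integer $D$ and every positive integer $m\le\varepsilon D^\kappa$, the map $\cV_D\to K[\![x]\!]/\fm^m$ is surjective.
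\end{proposition}

\begin{proof}
Order $\N^g$ first by total degree and then lexicographically. The \emph{initial exponent} of a nonzero element of $K[\![z]\!]$ is the least exponent occurring in it.

By Lemma~\ref{lem:zero}, $f_P=0$ only if $P$ vanishes on $G$. So $\dim\cV_D$ is the Hilbert function of the closure of $G$, and Noether normalisation gives
\[
\dim\cV_D\ge\frac{D^{g+s}}{(g+s)!}=\frac{(D^\kappa)^g}{(g+s)!}.
\]
Exactly $\dim\cV_D$ initial exponents occur in $\cV_D$, and by Lemma~\ref{lem:zero} they lie in the box $[0,c_1D^\kappa]^g$. For $\delta>0$, at most $g(\delta D^\kappa+1)(c_1D^\kappa+1)^{g-1}$ lattice points of this box have a coordinate smaller than $\delta D^\kappa$. Fix $\delta$ small enough. For every large $D$, there is then an $f_P\in\cV_D$ whose initial exponent $\beta$ has all its coordinates at least $\delta D^\kappa$.

Near $(0,0)$, the addition of $G$ is given by bihomogeneous polynomials $Q_0,\dots,Q_L$, of some common bidegree $(b_1,b_2)$ with $b_1\ge1$, which do not all vanish at $(0,0)$. Writing $f=(f_0,\dots,f_L)$, we get
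\[
Q_j(f(z),f(w))=\rho(z,w)\,f_j(z+w)
\]
for a unit $\rho\in K[\![z,w]\!]$ independent of $j$. For every $\gamma\in\N^g$, the series
\[
\partial_w^\gamma\big(\rho(z,w)^Df_P(z+w)\big)\Big|_{w=0}=\partial_w^\gamma\,P\big(Q_0(f(z),f(w)),\dots,Q_L(f(z),f(w))\big)\Big|_{w=0}
\]
therefore belongs to $\cV_{b_1D}$. By the Leibniz rule, it is $\rho(z,0)^D\partial^\gamma f_P(z)$ plus terms of order greater than $|\beta|-|\gamma|$. If $\gamma_j\le\beta_j$ for all $j$, its initial exponent is thus $\beta-\gamma$.

Hence every $\alpha\in\N^g$ with $|\alpha|\le\delta D^\kappa$ is an initial exponent in $\cV_{b_1D}$. By triangularity, $\cV_{b_1D}$ surjects onto $K[\![z]\!]/\fm^m$ for $m\le\delta D^\kappa$. Finally, $f_0$ is a unit and $f_0\cV_D\subseteq\cV_{D+1}$, so surjectivity persists when the degree increases. This gives the statement for all large degrees, with a smaller constant.
\end{proof}

\subsection{The determinant}\label{subsec:det}

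\begin{construction}[Interpolation determinant]\label{con:det}
Let $D$ be a large integer. Put
\[
m:=\lfloor\varepsilon D^\kappa\rfloor,\qquad Y:=D^{s/g},\qquad I:=\{\beta\in\N^g\mid|\beta|<m\},\qquad N:=|I|.
\]
The assumption $s\ge g$ gives $m\le DY\le Y^2$. The sum $\Sigma:=\sum_{\beta\in I}\beta_j$ does not depend on $j$. By the symmetry between $\beta_1,\dots,\beta_g$ and $m-1-|\beta|$, it equals
\[
\Sigma=\frac{N(m-1)}{g+1}.
\]
In particular $ND^\kappa=O(\Sigma)$.

By Proposition~\ref{prop:interpolation}, there are monomials $P_1,\dots,P_N$ of degree $D$ such that $f_{P_1},\dots,f_{P_N}$ is a basis of $K[\![x]\!]/\fm^m$. Let $\Delta\in K^\times$ be its determinant with respect to the basis $(x^\beta)_{\beta\in I}$.
\end{construction}

We estimate $\Delta$ at every place of $K$.

\begin{lemma}[Archimedean places]\label{lem:arch}
For every embedding $\sigma:K\to\C$,
\[
\log|\sigma(\Delta)|\le-\frac s2\,\Sigma\log D+O(\Sigma).
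\]
\end{lemma}

\begin{proof}
On $\C[\![z]\!]/\fm^m$, both multiplication by $\theta^D$ and the change of basis from $(x^\beta)$ to $(z^\beta)$ are unipotent. So $\sigma(\Delta)$ is the determinant of the matrix of the coefficients of $z^\beta$ in the entire functions $P_l(\Theta_0,\dots,\Theta_L)$. By Cauchy's inequality on the polydisc of radius $R$, such a coefficient has absolute value at most $R^{-|\beta|}\exp(c_0D(1+R^2))$. Since $\sum_{\beta\in I}|\beta|=g\Sigma$, we obtain
\[
\log|\sigma(\Delta)|\le\log N!+c_0ND(1+R^2)-g\Sigma\log R.
\]
Take $R:=D^{s/(2g)}$. Then $DR^2=D^\kappa$, and $\log N!\le gN\log m=O(\Sigma)$.
\end{proof}

The coefficients of the $F_j$ as polynomials in $t$, and the coefficients of the $\omega_i$ in the basis $dx_1,\dots,dx_g$, are finitely many algebraic power series $a(x)$. By Eisenstein's theorem, there is an integer $e\ge1$ such that $e\cdot a(ex)\in\cO_K[\![x]\!]$ for each of them. We take $D$ so large that $Y>e$.

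\begin{lemma}[Small and large primes]\label{lem:crude}
We have $|\Delta|_v\le1$ for every place $v\mid p$ with $p>m$, and
\[
\sum_{p\le Y}\sum_{v\mid p}n_v\log|\Delta|_v\le O(\Sigma).
\]
\end{lemma}

\begin{proof}
Let $d_m:=\operatorname{lcm}(1,\dots,m)$, and let $b$ bound the total degrees of the $F_j$ in $t$. The differential of $u_i(ex)$ has integral coefficients, so $d_mu_i(ex)$ is integral modulo $\fm^m$. Hence $ed_m^bf_j(ex)$ is integral modulo $\fm^m$. Every entry of the matrix defining $\Delta$ thus becomes integral after multiplication by $e^{m+D}d_m^{bD}$. This proves the first assertion.

Since $|d_m|_v\ge1/m$ for every $v$, the sum in the second assertion is at most
\[
N(m+D)\log e+NbD\,\pi(Y)\log m,
\]
where $\pi(Y)$ is the number of primes up to $Y$. We have $\log m\le2\log Y$, so Chebyshev's bound gives $\pi(Y)\log m=O(Y)$. As $DY=D^\kappa$, the total is $O(\Sigma)$.
\end{proof}

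The conjugate filtration enters at the remaining primes.

\begin{proposition}[Intermediate primes]\label{prop:middle}
If $D$ is large enough, then for every place $v\mid p$ with $Y<p\le m$,
\[
\log|\Delta|_v\le r_v\,\Sigma\,\frac{\log p}p,\qquad\text{where}\quad r_v:=s-\dim(S_v\cap C_v).
\]
\end{proposition}

\begin{proof}
Spread out the data of Construction~\ref{con:group}. For large $D$, the inequality $p>Y$ excludes any fixed finite set of primes. We may thus assume that $v$ is unramified and prime to $e$, that $A$, $U$ and the coordinates $x_j$ have good reduction, and that the reductions of the $\eta_i$ form a basis of $S_v$ and are represented on $U_v$ by the reductions $\bar\omega_i$.

Write $r:=r_v$. Apply a matrix in $\GL_s(\cO_v)$ to the $\eta_i$, and the same matrix to the $\omega_i$ and $u_i$, so that the last $s-r$ classes reduce to a basis of $S_v\cap C_v$. The $f_j$ remain polynomials in the $u_i$ with coefficients in $\cO_v[\![x]\!]$. By properties (2) and (3) of Section~\ref{subsec:review}, the Cartier operator induces a semilinear injection of $H_v/C_v$ into $H^0(A_v,\Omega^1)$. Hence $\Car\bar\omega_i=0$ for $i>r$, while $\Car\bar\omega_1,\dots,\Car\bar\omega_r$ extend to linearly independent global forms. Global forms on an abelian variety are translation invariant, so their values at the origin are linearly independent too.

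Write $u_i=\sum_{\beta\ne0}u_{i,\beta}x^\beta$. Since $du_i$ is integral, $\beta_ju_{i,\beta}\in\cO_v$ for every $j$. So $u_{i,\beta}\in\cO_v$ unless $\beta\in p\N^g$, and $pu_{i,p\gamma}\in\cO_v$ for $0<|\gamma|<p$. Put
\[
h_i:=\sum_{0<|\gamma|<p}\big(\overline{pu_{i,p\gamma}}\big)^{1/p}x^\gamma\in k_v[x].
\]
Modulo $\fm^{p^2}$, the series $pu_i$ is integral and reduces to $h_i^p$. The formula for the Cartier operator shows that $dh_i$ and $\Car\bar\omega_i$ have the same coefficient of $x^\gamma dx_j/x_j$ whenever $|\gamma|<p$. As $h_i$ has degree less than $p$ and no constant term, it follows that $h_i=0$ for $i>r$. It also follows that the linear parts of $h_1,\dots,h_r$ are linearly independent.

We can therefore choose $y_1,\dots,y_g\in\cO_v[x]$, without constant terms, such that $\cO_v[\![x]\!]=\cO_v[\![y]\!]$ and $y_i$ lifts $h_i$ for $i\le r$. Recall that $m\le Y^2<p^2$. Modulo $\fm^m$ we then have
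\[
u_i\in\frac{y_i^p}p+\cO_v[\![y]\!]\quad(i\le r),\qquad\qquad u_i\in\cO_v[\![y]\!]\quad(i>r).
\]
The set
\[
\Lambda:=\Big\{\sum_{\beta\in I}a_\beta y^\beta\ \Big|\ |a_\beta|_v\le p^{(\beta_1+\dots+\beta_r)/p}\Big\}
\]
is a subring of $K_v[\![y]\!]/\fm^m$. It contains the images of $\cO_v[\![x]\!]$ and of all the $u_i$, hence those of all the $f_{P_l}$. The bases $(x^\beta)_{\beta\in I}$ and $(y^\beta)_{\beta\in I}$ differ by a matrix in $\GL_N(\cO_v)$, so we may compute $|\Delta|_v$ in the second one. The ultrametric inequality gives
\[
|\Delta|_v\le\prod_{\beta\in I}p^{(\beta_1+\dots+\beta_r)/p}=p^{r\Sigma/p}.\qedhere
\]
\end{proof}

\subsection{The inequality}

We now drop the assumptions on $A$ and $S$.

\begin{theorem}\label{thm:one}
Let $A$ be an abelian variety over a number field $K$. For every subspace $S\subseteq H^1_{\dR}(A)$,
\[
\Mean\big(\dim(S_v\cap C_v)\big)\le\tfrac12\dim S.
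\]
\end{theorem}

\begin{proof}
The statement is unchanged by isogenies and by finite extensions of $K$. Suppose that $A=A'\times A''$. Let $S'$ be the intersection of $S$ with $H^1_{\dR}(A')$, and let $S''$ be its projection to $H^1_{\dR}(A'')$. With the evident notation,
\[
\dim(S_v\cap C_v)\le\dim(S'_v\cap C'_v)+\dim(S''_v\cap C''_v)
\]
for almost all $v$. By subadditivity of $\Mean$, we may thus assume that $A$ is absolutely simple of dimension $g\ge1$.

Let $\ell$ be the first Chern class of an ample line bundle. The pairing $(\eta,\eta')\mapsto\eta\cup\eta'\cup\ell^{g-1}$ is perfect on $H$, hence on $H_v$ for almost all $v$. It sends $C_v\times C_v$ into $F^{g+1}_{\con}H^{2g}_{\dR}(A_v)=0$. So $C_v$ is its own orthogonal, and $S_v^\perp\cap C_v=(S_v+C_v)^\perp$. Counting dimensions gives
\[
\dim(S^\perp_v\cap C_v)-\tfrac12\dim S^\perp=\dim(S_v\cap C_v)-\tfrac12\dim S.
\]
After replacing $S$ by $S^\perp$ if necessary, we may assume that $s\ge g$.

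The preceding subsections now apply. Insert Lemmas~\ref{lem:arch} and~\ref{lem:crude} and Proposition~\ref{prop:middle} into the product formula for $\Delta$, and divide by $\Sigma$. This yields
\[
\frac s2\log D\le\sum_{Y<p\le m}\frac{\log p}p\sum_{v\mid p}n_vr_v+O(1).
\]
By Mertens' estimate, $\sum_{Y<p\le m}(\log p)/p=\log D+O(1)$. Thus, if we put
\[
\Psi(x):=\sum_{p\le x}\frac{\log p}p\sum_{v\mid p}n_v\Big(\dim(S_v\cap C_v)-\frac s2\Big),
\]
where finitely many places are omitted, then $\Psi(m)-\Psi(Y)$ is bounded above.

Given a large real number $x$, take $D:=\lfloor x^{1/\kappa}\rfloor$, and put $\vartheta:=s/(g+s)<1$. The ratios $m/x$ and $Y/x^\vartheta$ stay between positive constants. Using Mertens' estimate once more, we find that $\Psi(x)-\Psi(x^\vartheta)$ is bounded above. Iterating gives $\Psi(x)\le O(\log\log x)$, which proves the theorem.
\end{proof}

\section{Semistability in all degrees}

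This section extends Theorem~\ref{thm:one} to tensors, and then derives the results stated in the introduction.

\subsection{The instability flag of a tensor}

The method of this subsection is that of \cite{RR,Totaro}. The only additional point is that the resulting inequality survives reduction at almost all places.

Let $H$ be a finite-dimensional vector space. For $n\ge1$, every nonzero tensor in $H^{\otimes n}$ is unstable under $\GL(H)$, because of the scalars. It therefore has an optimal destabilising cocharacter in the sense of Kempf \cite{Kempf}. The known description of its leading term takes the following form.

\begin{theorem}[{\cite[Proposition~1.12]{RR}; see also \cite[Section~9]{Ness}}]\label{thm:kempf}
Let $H$ be a finite-dimensional vector space over $\Qbar$, and let $\xi\in H^{\otimes n}$ be nonzero, with $n\ge1$. There are a grading $H=H_1\oplus\dots\oplus H_l$, with $H_j$ of integer weight $\lambda_j$ and $\lambda_1>\dots>\lambda_l$, and an integer $\mu>0$, with the following properties.
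\begin{enumerate}
\item All homogeneous components of $\xi$ have weight at least $\mu$.
\item Let $\xi_\mu$ be the component of weight $\mu$. There are a homogeneous polynomial function $\Phi$ of degree $d\ge1$ on the weight $\mu$ part of $H^{\otimes n}$, and an integer $a\ge1$, such that $\Phi(\xi_\mu)\ne0$ and
\[
\Phi(\gamma\cdot\zeta)=\prod_{j=1}^l\det(\gamma_j)^{a\lambda_j}\,\Phi(\zeta)
\]
for all $\zeta$ of weight $\mu$ and all $\gamma=(\gamma_j)\in\prod_j\GL(H_j)$.
\end{enumerate}
\end{theorem}

A subspace $C\subseteq H$ defines a filtration with $F^0=H$, $F^1=C$ and $F^2=0$. We write $\lev_C$ for the level in the induced filtration of $H^{\otimes n}$.

\begin{proposition}\label{prop:flag}
Let $H$ be a finite-dimensional vector space over a number field $K$, and let $\xi\in H^{\otimes n}$ be nonzero, with $n\ge1$. After a finite extension of $K$, there are subspaces $S_1\subseteq\dots\subseteq S_l=H$ and rational numbers $\nu_1,\dots,\nu_l$ with the following properties. We have $\nu_j>0$ for $j<l$, and $\sum_j\nu_j\dim S_j=n$. Moreover, for almost all $v$ and every subspace $C\subseteq H_v$,
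\[
\lev_C\xi_v\le\sum_{j=1}^l\nu_j\dim(S_{j,v}\cap C).
\]
\end{proposition}

\begin{proof}
Extend $K$ so that the objects of Theorem~\ref{thm:kempf} are defined over it. Put
\[
S_j:=H_1\oplus\dots\oplus H_j,\qquad\nu_j:=\frac ad(\lambda_j-\lambda_{j+1}),\qquad\text{with }\lambda_{l+1}:=0.
\]
Taking for $\gamma$ a scalar in (2) gives $nd=a\sum_j\lambda_j\dim H_j$, that is, $\sum_j\nu_j\dim S_j=n$. For almost all $v$, the grading, the polynomial identity in (2) and the nonvanishing of $\Phi(\xi_\mu)$ all reduce modulo $v$. Fix such a place, and drop it from the notation.

Let $C_j\subseteq H_j$ be the image of $C\cap S_j$ in $S_j/S_{j-1}=H_j$. There is an automorphism $\psi$ of $H$ which preserves the flag, acts as the identity on its graded pieces, and sends $C$ to $C':=\bigoplus_jC_j$. Indeed, to define $\psi^{-1}$, lift each $C_j$ to $C\cap S_j$ and take the identity on a complement of $C_j$ in $H_j$.

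The map $\psi-1$ strictly increases weights. By (1), the weight $\mu$ component of $\psi\xi$ is therefore still $\xi_\mu$. The filtration defined by $C'$ is compatible with the grading, so
\[
\lev_{C'}\xi_\mu\ge\lev_{C'}\psi\xi=\lev_C\xi=:i.
\]

Let $t$ be an indeterminate. Let $\gamma(t)$ act by $t$ on each $C_j$, and trivially on a complement of $C_j$ in $H_j$. The coordinates of $\gamma(t)\xi_\mu$ are polynomials divisible by $t^i$. Hence $t^{di}$ divides
\[
\Phi(\gamma(t)\xi_\mu)=t^{a\sum_j\lambda_j\dim C_j}\,\Phi(\xi_\mu)\ne0.
\]
So $i\le\frac ad\sum_j\lambda_j\dim C_j$. Since $\dim C_1+\dots+\dim C_j=\dim(S_j\cap C)$, summation by parts gives the required inequality.
\end{proof}

\begin{corollary}\label{cor:tensor}
Let $A$ be an abelian variety over a number field, and put $H:=H^1_{\dR}(A)$. Give $H_v^{\otimes n}$ the filtration defined by $C_v$. For every subspace $V\subseteq H^{\otimes n}$,
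\[
\Mean(\deg V_v)\le\frac n2\dim V.
\]
\end{corollary}

\begin{proof}
We may assume that $n\ge1$ and $V\ne0$. Suppose first that $V$ is spanned by one tensor $\xi$, and apply Proposition~\ref{prop:flag} with $C=C_v$. For $j<l$, the coefficient $\nu_j$ is positive and Theorem~\ref{thm:one} applies to $S_j$. For $j=l$, we have $\dim(S_{l,v}\cap C_v)=\frac12\dim S_l$ at almost all places. Thus
\[
\Mean(\lev\xi_v)\le\frac12\sum_j\nu_j\dim S_j=\frac n2.
\]

In general, let $\xi_1,\dots,\xi_r$ be a basis of $V$, and put
\[
\xi:=\sum_{w\in\mathfrak S_r}\operatorname{sgn}(w)\,\xi_{w(1)}\otimes\dots\otimes\xi_{w(r)}\in H^{\otimes nr}.
\]
For almost all $v$, the tensor $\xi_v$ is a nonzero multiple of the same expression formed from a basis of $V_v$ adapted to the filtration. So $\deg V_v\le\lev\xi_v$, and the first case applies.
\end{proof}

\subsection{Proof of the main results}

\begin{theorem}\label{thm:semistable}
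Let $X$ be a smooth projective image of a product of curves over a number field $K$. For every subspace $V\subseteq H^n_{\dR}(X)$, we have $\Mean(\deg V_v)\le\frac n2\dim V$.
\end{theorem}

\begin{proof}
Call a linear map \emph{admissible} if it is injective and its reductions respect the filtrations at almost all places. By Corollary~\ref{cor:tensor}, it is enough to find, after a finite extension of $K$, an abelian variety $A$ and an admissible map $H^n_{\dR}(X)\to H^1_{\dR}(A)^{\otimes n}$.

Choose a surjection $Z_1\times\dots\times Z_r\to X$, where the $Z_j$ are smooth projective geometrically connected curves with a rational point. Pullback along a surjection of smooth projective varieties is injective in characteristic zero, so it is admissible.

Let $J_j$ be the Jacobian of $Z_j$, and let $E$ be any elliptic curve. Define a graded map
\[
H^*_{\dR}(Z_j)\longrightarrow H^*_{\dR}(J_j\times E)
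\]
as follows. It sends $1$ to $1$. In degree one it is the inverse of the pullback isomorphism $H^1_{\dR}(J_j)\to H^1_{\dR}(Z_j)$. In degree two it is any isomorphism onto $H^2_{\dR}(E)$. This map is admissible. Indeed, in degree one the pullback reduces to a bijective filtered map between spaces whose first steps have the same dimension. In degree two, both lines have level one.

Put $A:=\prod_j(J_j\times E)$. By Lemma~\ref{lem:kunneth}, the tensor product of these maps is an admissible map $H^n_{\dR}(\prod_jZ_j)\to H^n_{\dR}(A)$. By the same lemma, the antisymmetrisation map $H^n_{\dR}(A)\to H^1_{\dR}(A)^{\otimes n}$ is admissible. The composite of the three maps is the one we need.
\end{proof}

\begin{theorem}\label{thm:dimension}
Let $X$ be a smooth projective image of a product of curves over a field $k$ of characteristic zero. For all $n,i\ge0$,
\[
\dim F^i_{\con}H^n_{\dR}(X)\le\sum_{a=i}^{n-i}h^{a,n-a}(X).
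\]
\end{theorem}

\begin{proof}
Put $V:=F^i_{\con}H^n_{\dR}(X)$ and $r:=\dim V$. Write $h_a:=h^{n-a,a}(X)$, so that $h_a=h_{n-a}$, and put $b:=\sum_{a=i}^{n-i}h_a$.

Suppose first that $k$ is a number field. For almost all $v$, the space $V_v$ has dimension $r$ and lies in $F^i_{\con}$. If $2i>n$, then $\deg V_v\ge ir$, and Theorem~\ref{thm:semistable} forces $r=0$.

If $2i\le n$, let $r_a$ be the dimension of the $a$-th graded piece of $V_v$. We have $r_a=0$ for $a<i$, and $r_a\le h_a$ by property (4) of Section~\ref{subsec:review}. Put $c:=\frac n2-i+\frac12>0$. The number $a-\frac n2-c$ is negative for $a\le n-i$ and positive for $a>n-i$. Hence
\[
\deg V_v-\frac n2r-cr=\sum_{a\ge i}\Big(a-\frac n2-c\Big)r_a\ \ge\ \sum_{a=i}^{n-i}\Big(a-\frac n2-c\Big)h_a=-cb,
\]
where the last equality uses Hodge symmetry. So $\deg V_v-\frac n2r\ge c(r-b)$ for almost all $v$, and Theorem~\ref{thm:semistable} gives $r\le b$.

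For general $k$, we may assume that $k$ is algebraically closed, since extending scalars does not decrease $r$. Choose a basis of $V$, and a finitely generated ring $R$ as in Definition~\ref{def:con} which works for all its members. Enlarge $R$ so that three further conditions hold: the Hodge and de Rham cohomology modules of $\mathcal X$ are free and commute with base change; the chosen classes form a basis of a direct summand; and the surjection from a product of curves extends over $R$.

Choose a homomorphism from $R$ to a number field $K$. Its image lies in $\cO_K[1/M]$ for some integer $M\ge1$, and closed points of $\Spec\cO_K[1/M]$ map to closed points of $\Spec R$. The fibre $\mathcal X_K$ is an image of a product of curves with the same Hodge numbers as $X$. The chosen classes give $r$ linearly independent elements of $F^i_{\con}H^n_{\dR}(\mathcal X_K)$, so the first case applies.
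\end{proof}

\begin{corollary}\label{cor:density}
Let $X$ be a smooth projective image of a product of curves over a number field.
\begin{enumerate}
\item If $\xi\in H^n_{\dR}(X)$ is nonzero and $2i>n$, then the set of places where $\xi_v\in F^i_{\con}$ has upper mean at most $n/(2i)$.
\item Let $V:=F^i_{\con}H^{2i}_{\dR}(X)$. Outside a set of places of upper mean zero, the Cartier operator maps $V_v$ injectively into $H^i(X_v,\Omega^i)$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the indicator function of the set is at most $\frac1i\lev\xi_v$. In (2), the kernel of the map is $V_v\cap F^{i+1}_{\con}$, whose dimension is at most $\deg V_v-i\dim V$. Both statements thus follow from Theorem~\ref{thm:semistable}.
\end{proof}

\subsection{Powers of an elliptic curve}

We finish with the sharpness of the two theorems, and with a case of \eqref{eq:problem} for $n=2i$. For an elliptic curve, the line $C_v$ is the line of holomorphic forms exactly when the reduction is supersingular.

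\begin{examples}\label{ex:sharp}\
\begin{enumerate}
\item Let $E$ be an elliptic curve with complex multiplication over $\Qbar\subseteq\C$, and let $X:=E^g$. Divisor classes span $H^{1,1}(X)$. So the products of $i$ divisor classes with a class of degree $n-2i$ span $\bigoplus_{a=i}^{n-i}H^{a,n-a}(X)$. These products lie in $F^i_{\con}$. Hence Theorem~\ref{thmA} is an equality for $X$, for all $n$ and $i$.
\item Let $E$ be the curve $y^2=x^3-x$ over $\Q$, and let $\xi$ be a nonzero holomorphic $n$-form on $E^n$. For large $p$, the level of $\xi_p$ is $n$ if $p\equiv3\pmod4$, and $0$ otherwise. Hence Theorem~\ref{thmB} is an equality for the line spanned by $\xi$.
\end{enumerate}
\end{examples}

\begin{corollary}\label{cor:elliptic}
Let $E$ be an elliptic curve over $\Q$, and let $X:=E^g_{\Qbar}$. For every $i$, the space $F^i_{\con}H^{2i}_{\dR}(X)$ is spanned by classes of algebraic cycles.
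\end{corollary}

\begin{proof}
If $E$ has complex multiplication, this is Examples~\ref{ex:sharp}\,(1). Suppose that it does not, and put $H:=H^1_{\dR}(E_{\Qbar})$. As a representation of $\GL(H)$, the space $H^{2i}_{\dR}(X)=\bigwedge^{2i}(H^{\oplus g})$ is a direct sum of copies of $\Sym^{2j}H\otimes(\det H)^{i-j}$ with $0\le j\le i$. At almost all places this decomposition respects the conjugate filtration, which is defined by a cocharacter of $\GL(H_v)$. The summands with $j=0$ make up the invariants of $\SL(H)$. By classical invariant theory they are spanned by products of invariants of degree two, and the latter are spanned by divisor classes.

It remains to rule out a nonzero $\xi\in\Sym^{2j}H$, with $j\ge1$, of level at least $j$ at almost all places. Factor $\xi$ into $2j$ linear factors over a number field. For almost all $v$, the level of $\xi_v$ is the multiplicity of the line $C_v$ among the reductions of these factors. At most two lines have multiplicity at least $j$ in $\xi$, so $C_v$ is almost always the reduction of one of them.

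By Elkies \cite{Elkies}, $E$ has infinitely many supersingular primes. Hence one of these lines is the line of holomorphic forms. By Serre \cite{Serre81}, the supersingular primes have density zero. So there is a second line, and it reduces to $C_v$ on a set of places of upper mean one. This contradicts Theorem~\ref{thm:one}.
\end{proof}

\begin{remark}
The last step needs only a bound smaller than one. It could also be deduced from the density one form of Bost's theorem in \cite[Section~2.3]{Tang}. The proof of Theorem~\ref{thmA}, in contrast, uses the exact constant $\frac12$ of Theorem~\ref{thm:one}.
\end{remark}

\end{document}
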